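\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,vmargin={3cm,3cm},hmargin={2.5cm,2.5cm}]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\bl}{\boldsymbol{\ell}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\title{\bf Exact laws for distances and Voronoi cells in random maps with arbitrary faces and genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the joint law of the distances from a uniform vertex to $k$ marked corners in a random map of any genus with arbitrary face degrees. The answer is a finite sum of diagrams, built from a Christoffel--Darboux kernel and from the ordinary generating functions of maps. It comes from a chain of independent Wishart matrices, indexed by the distance, whose size is sent to zero. The same chain shows that the Voronoi cells of random points in a bipartite map have exactly uniform sizes, whatever the face degrees. In particular, the Voronoi masses in the stable carpets and gaskets are uniform on the simplex.
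\end{abstract}

\setlength{\parindent}{0pt}
\setlength{\parskip}{6pt}

\section*{Introduction}

Distances in the stable trees of Duquesne and Le Gall \cite{DLG} are known very explicitly. The distance between two uniform points has a generalized Mittag-Leffler law. The line-breaking construction of Goldschmidt and Haas \cite{GH}, which extends that of Aldous \cite{Aldous} for the Brownian tree, describes the subtree spanned by any number of such points. Behind these results is the algebra of independent Gamma variables, which produces a Dirichlet law each time the tree is cut at random. The same trees, or the looptrees dual to them, code the scaling limits of random maps: the Brownian sphere \cite{LG13,Mi13}, the Brownian surfaces of higher genus \cite{BM}, and the stable carpets and gaskets which arise when the faces are large \cite{LGM,CMR}. For maps, exact laws have been much harder to find. We consider two basic questions.

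The first is the law of the distances between random points. For two points on the sphere, it was answered by Ambj{\o}rn and Watabiki \cite{AW}, by Bouttier, Di Francesco and Guitter \cite{BDG03}, and, for arbitrary face weights, by Bouttier and Guitter \cite{BG12}. Their solution may be summarized as follows. Take the linear form whose $n$th moment counts planar maps with a boundary of length $n$. Then the $\ell$th coefficients in the three-term recurrence of its orthogonal polynomials count planar maps with a marked vertex within distance $\ell$ of the root. Three points in a planar quadrangulation are treated in \cite{BG08}.

In positive genus, the bijection of \cite{CMS} reduces the question to infinite sums over labellings. For quadrangulations, Chapuy \cite{Ch10} described the limiting distance profile as a biased version of the planar one, and Guitter \cite{Gu10} computed the limiting two-point function on the torus. To our knowledge, the planar solution has had no counterpart in positive genus. Di Francesco \cite{DF} suggested that some matrix model should account for the genus and the distance at the same time, and the problem of finding explicit two-point functions in higher genus is raised at the end of \cite{BG12}.

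The second question is how $k$ random points share the mass, when each receives the part of the space which is closest to it. Chapuy \cite{Ch19} conjectured that on Brownian surfaces these Voronoi masses are uniform on the simplex. Guitter \cite{Gu17} gave a calculation for two points on the sphere, and Sun \cite{Sun} gave a representation by integrals over schemes. Uniformity was proved for the Brownian tree and for continuum unicellular maps by Addario-Berry, Angel, Chapuy, Fusy and Goldschmidt \cite{ABACFG}. It fails for the other stable trees (see Section~\ref{sec:trees}), so one might expect it to fail for maps with large faces too.

Our aim is to answer both questions for arbitrary face degrees and arbitrary genus. We replace the Gamma variables of the tree case by their matrix analogues, $N\times N$ Wishart matrices, one for each value of the distance. Expectations in this model are polynomials in $N$, and their linear terms count maps according to distances from a vertex. This gives a finite formula for the joint law of the distances from one vertex to any number of marked corners, which in the simplest case is the planar solution above. An integration by parts in the same model shows that the sizes of Voronoi cells in bipartite maps are exactly uniform. The face degrees play no role in this, and so uniformity extends to all the stable carpets and gaskets, whose dimensions range over $(2,4)$.

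The results are stated in Section~\ref{sec:main}. Section~\ref{sec:tools} introduces the Wishart chain and establishes the identities which it satisfies. The theorems are proved in Section~\ref{sec:proofs}. Section~\ref{sec:complements} discusses trees, Brownian surfaces and tridiagonal matrix models.

\section{Main results}\label{sec:main}

A \emph{map} is a finite connected graph, possibly with loops and multiple edges, cellularly embedded in a closed oriented surface and considered up to orientation-preserving homeomorphism. We write $d$ for its graph distance. A map \emph{with $s$ boundaries} has $s$ distinct numbered faces, each with a distinguished corner. The other faces are called \emph{inner}. The weight of a map is
\[
w(\m)=\prod_{f\text{ inner}}q_{\deg f},
\]
an element of the ring $\A$ of formal power series in $q_1,q_2,\dots$ with rational coefficients.

\subsection{A Christoffel--Darboux kernel}

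For $n_1,\dots,n_s\ge1$, let $W_g(n_1,\dots,n_s)$ be the total weight of the maps of genus $g$ with $s$ boundaries of degrees $n_1,\dots,n_s$. We set $W_0(0)=1$, which accounts for the map with one vertex and no edge, and we let $W_g(n_1,\dots,n_s)=0$ in all other cases where some $n_i$ is zero. These classical series involve no distances, and they are computed by the topological recursion \cite[Chapter 3]{Eynard}. Define linear forms on polynomials by
\[
\mu_{g,s}\big[x_1^{n_1}\cdots x_s^{n_s}\big]=W_g(n_1,\dots,n_s),\qquad \mu=\mu_{0,1}.
\]
The Hankel matrix $\bar H_\ell=(W_0(a+b))_{0\le a,b<\ell}$ is invertible over $\A$. Indeed, at $q=0$ it is the moment matrix of the semicircle law. Set
\[
K_\ell(x,y)=\sum_{0\le a,b<\ell}(\bar H_\ell^{-1})_{ab}\,x^ay^b .
\]
This is the Christoffel--Darboux kernel of the orthogonal polynomials studied in \cite{BG12}. Writing $\mu_z$ for $\mu$ acting on the variable $z$, we have
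\begin{equation}\label{eq:repro}
\mu_z\big[K_\ell(x,z)K_\ell(z,y)\big]=K_\ell(x,y).
\end{equation}

\subsection{Distances}

Fix $g\ge0$, $k\ge1$ and $p_1,\dots,p_k\ge1$. Consider pairs $(\m,v)$, where $\m$ has genus $g$ and $k$ boundaries of degrees $p_1,\dots,p_k$, and $v$ is a vertex of $\m$. Let $o_i$ be the vertex at the distinguished corner of the $i$th boundary. A boundary of degree 2 is just a marked oriented edge which has been opened up. For $\bl=(\ell_1,\dots,\ell_k)$, let
\[
G_g(\bl)=\sum_{(\m,v)}w(\m)\prod_{i=1}^k\ind_{\{d(v,o_i)\le\ell_i\}},\qquad
\widehat G_g(\bl)=\sum_{(\m,v)}w(\m)\Big(\min_{1\le i\le k}\big(\ell_i-d(v,o_i)\big)\Big)_+ .
\]
Then $G_g(\bl)=\widehat G_g(\ell_1+1,\dots,\ell_k+1)-\widehat G_g(\bl)$, and $\widehat G_g(\bl)=0$ if some $\ell_i$ is zero. Up to normalization, the coefficient of a monomial in $G_g$ is the joint distribution function of $d(v,o_1),\dots,d(v,o_k)$, for a uniform vertex $v$ in a uniform map with the corresponding face degrees. So it suffices to compute $\widehat G_g$.

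\begin{center}
\fbox{\begin{minipage}{0.88\textwidth}
\textsc{A diagram consists of}
\begin{itemize}
\item integers $r_1,\dots,r_k\ge1$, which define the set of \emph{positions} $I=\{(i,a):1\le i\le k,\ a\in\mathbb Z/r_i\mathbb Z\}$ and its permutation $\gamma(i,a)=(i,a+1)$;
\item a permutation $\eta$ of $I$ such that $\eta^{-1}\gamma$ has a single cycle;
\item a partition of the set of cycles of $\eta$ into \emph{blocks}, and an integer $g_B\ge0$ for each block $B$.
\end{itemize}
\end{minipage}}
\end{center}

Write $c(\eta)$ for the number of cycles of $\eta$, and $|B|$ for the number of cycles in $B$. The \emph{order} of the diagram is
\[
|I|-c(\eta)+\sum_B\big(2g_B+2|B|-2\big).
\]
A diagram $\Delta$ acts on a polynomial $f$ in the variables $(x_j,j\in I)$ as follows. First identify the variables within each cycle of $\eta$. Then, for each block $B$, apply $\mu_{g_B,|B|}$ to the variables of its cycles. We denote the result by $\Delta[f]\in\A$.

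A position is \emph{idle} if it is a fixed point of $\eta$ which forms a block on its own, with $g_B=0$. The diagram is \emph{reduced} if the only positions which may be idle are $(1,0),\dots,(k,0)$. A cycle of length $j\ge2$ adds $j-1\ge j/2$ to the order, and a block with $(g_B,|B|)\ne(0,1)$ adds at least $|B|$. Hence
\begin{equation}\label{eq:nonidle}
\text{the number of non-idle positions is at most twice the order.}
\end{equation}
In particular, there are finitely many reduced diagrams of each order.

\begin{thm}\label{thm:dist}
For all $g\ge0$, $k\ge1$, $p_1,\dots,p_k\ge1$ and $\ell_1,\dots,\ell_k\ge1$,
\[
\widehat G_g(\bl)=\sum_\Delta(-1)^{|I|-k}\ \Delta\bigg[\prod_{i=1}^k\Big(x_{i,0}^{p_i}\prod_{a\in\mathbb Z/r_i\mathbb Z}K_{\ell_i}(x_{i,a},x_{i,a+1})\Big)\bigg],
\]
where the sum is over the reduced diagrams of order $2g+k-1$.
\end{thm}

The set of diagrams depends neither on the face weights nor on $\bl$. The distances enter only through the planar kernels $K_{\ell_i}$. For $g=0$ and $k=1$ there is one diagram, and we find $\widehat G_0(\ell)=\mu[x^pK_\ell(x,x)]$, which is a form of the solution of \cite{BG12}. To write out the next two cases, let
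\[
\dot K_{\ell,p}(x,y)=\tfrac12(x^p+y^p)K_\ell(x,y)-\mu_z\big[K_\ell(x,z)\,z^p\,K_\ell(z,y)\big].
\]

\begin{cor}\label{cor:small}
$\mathrm{(i)}$ On the sphere, with $k=2$, we have $\widehat G_0(\ell_1,\ell_2)=\mu\big[\dot K_{\ell_1,p_1}(x,x)\,\dot K_{\ell_2,p_2}(x,x)\big]$.

$\mathrm{(ii)}$ On the torus, with $k=1$, $K=K_\ell$ and $\dot K=\dot K_{\ell,p}$, we have
\begin{align*}
\widehat G_1(\ell)={}&\mu_{1,1}\big[\dot K(x,x)\big]-\mu_{0,2}\big[\dot K(x,y)K(x,y)\big]\\
&+\mu\big[\dot K(x,x)K(x,x)^2\big]-\mu_x\mu_y\big[\dot K(x,y)K(x,y)^3\big].
\end{align*}
\end{cor}

\begin{rem}
Here is a check. Take $q=0$, $p=6$ and $\ell=2$ in $\mathrm{(ii)}$. Then $K=1+xy$ and $\dot K=\frac12(x^6+y^6)(1+xy)-5-14xy$, and the formula reads $80-135+140-55=30$. On the other hand, there are ten rooted one-face maps on the torus with three edges. Each has two vertices, and so contributes $2+1$ to $\widehat G_1(2)$.
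\end{rem}

\begin{rem}
The theorem expresses $G_g(\bl)$ as a rational function of finitely many of the series $W$. When the face degrees are bounded, those series are algebraic \cite[Chapter 3]{Eynard}, and therefore so is $G_g(\bl)$.
\end{rem}

\subsection{Voronoi cells}

We now turn to bipartite maps without boundaries. Their vertices are properly coloured black and white, and a \emph{rooted} map has a distinguished black corner. A map with $n$ edges has $n$ black corners.

A \emph{marked map} is a bipartite map with $k$ numbered \emph{marks}, which are dangling half-edges inserted in black corners. Several marks may share a corner, in which case their order matters. The vertices which carry marks are the \emph{sources}. The distance to the set of sources changes by exactly one along each edge, and we orient every edge towards the sources.

Starting from an edge $e$, follow it to its lower end. Turn counterclockwise about that vertex until you meet an outgoing edge or a mark. In the first case, follow that edge and repeat. This traces a geodesic to a nearest source, and stops at one of the marks. The \emph{cell} of the mark $j$ is the set of edges which lead to $j$, and we write $m_j$ for its cardinality. The cells form a Voronoi partition of the edges, with ties broken as in Miermont \cite{Mi09}.

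\begin{thm}\label{thm:vor}
Fix a genus and a list of even face degrees for which bipartite maps exist, and let $n\ge1$ be their number of edges. Choose such a rooted map uniformly at random, and insert $k$ marks one after the other, each in a uniform black corner. Then $(m_1,\dots,m_k)$ is uniformly distributed on the vectors of non-negative integers with sum $n$.
\end{thm}

Here a mark splits its corner in two, so the $j$th mark has $n+j-1$ possible places.

For $\alpha\in(1,2)$, let $(\mathcal S_\alpha,D^*,\mathrm{Vol})$ be the stable carpet ($\alpha\ge3/2$) or gasket ($\alpha<3/2$) of Curien, Miermont and Riera \cite{CMR}. It is a random compact metric space of dimension $2\alpha$, equipped with a probability measure.

\begin{thm}\label{thm:stable}
Let $\alpha\in(1,2)$ and $k\ge2$. Given $\mathcal S_\alpha$, let $\xi_1,\dots,\xi_k$ be independent points with law $\mathrm{Vol}$, and let
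\[
V_j=\mathrm{Vol}\big(\{x:\ D^*(x,\xi_j)<D^*(x,\xi_i)\text{ for all }i\ne j\}\big).
\]
Then $(V_1,\dots,V_k)\sim\mathrm{Dir}(1,\dots,1)$.
\end{thm}

\section{Relationships in a chain of Wishart matrices}\label{sec:tools}

Give $q_p$ degree $p$. Throughout this section we fix $D\ge1$ and discard the monomials in $q$ of degree greater than $D$, so that all series become polynomials. We write $\tr$ for the trace of an $N\times N$ matrix and $\Tr$ for the full trace of a block matrix.

\begin{center}
\fbox{\begin{minipage}{0.88\textwidth}
\textsc{The Wishart chain}

\smallskip
Fix integers $N,u,L\ge1$ and an $N\times N$ diagonal matrix $\Lambda$ with positive diagonal entries. All the random matrices below are independent.
\begin{itemize}
\item For $0\le h\le L$, let $R_h=Z_hZ_h^*$, where $Z_h$ is a complex $N\times u$ matrix with density proportional to $\exp(-\tr(\Lambda Z_hZ_h^*))$.
\item In the \emph{general case}, $\Lambda=u\,\mathrm{Id}$, and $S_0,\dots,S_L$ are centred Gaussian Hermitian matrices with $\E[(S_h)_{ab}(S_h)_{cd}]=u^{-1}\ind_{\{a=d,\,b=c\}}$. In the \emph{bipartite case}, $\Lambda$ is arbitrary and $S_h=0$.
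\item Let $Q$ be the block tridiagonal matrix, indexed by $\{0,\dots,L\}$, with
\[
Q_{h-1,h}=\mathrm{Id},\qquad Q_{h,h}=S_h,\qquad Q_{h,h-1}=R_h .
\]
\item Let $\Theta=\exp\big(u\sum_{p\ge1}q_p\Tr(Q^p)/p\big)$.
\end{itemize}
\end{minipage}}
\end{center}

The matrix $R_0$ does not appear in $Q$, and will be used only in Section~\ref{sec:dist}. The matrix $Q$ is a random, matrix-valued version of the operator used for planar maps in \cite{BDG03}.

\subsection{Gluings and Wick's formula}

A \emph{polygon} is a cyclic sequence of oriented sides, with the interior on their left and with a distinguished corner. Each corner has an integer \emph{height} in $\{-1,\dots,L\}$, and consecutive heights differ by at most one. The \emph{trace} of a polygon is the trace of the ordered product of one matrix for each side: $R_h$ for a side going down from height $h$, $S_h$ for a flat side at height $h$, and $\mathrm{Id}$ for a side going up. Thus $\Tr(Q^p)$ is the sum of the traces of the polygons with $p$ sides and non-negative heights.

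A \emph{gluing} of a finite family of polygons identifies their sides in pairs, reversing orientations and respecting heights. The result is a possibly disconnected map, with heights on its vertices. A vertex with no lower neighbour is called a \emph{sink}.

Cut each flat side of height $h$ at its midpoint, and give that point height $h+\frac12$. Every side now goes up or down, and its \emph{level} is the height of its upper end. Let $\mathsf D$ be the set of down sides. After gluing, we identify $\mathsf D$ with the set of edges, oriented downwards. Let $\varphi(s)$ be the side which follows $s$ in its polygon. For $e\in\mathsf D$, let $\psi(e)$ be the first down side among $\varphi e,\varphi^2e,\dots$. A gluing is an involution $\iota$ of the sides, and $\rho=\varphi\iota$ turns a side clockwise about its starting vertex. For $e\in\mathsf D$, let $\sigma(e)$ be the first down side among $\rho e,\rho^2e,\dots$. Call a permutation of $\mathsf D$ \emph{admissible} if it preserves levels and all of its cycles at half-integer levels have length two.

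If an edge $e$ does not end at a sink, its \emph{parent} is the first outgoing edge met on turning counterclockwise from $e$ about its lower end. This makes $\mathsf D$ into a forest, whose roots are the edges ending at sinks.

The next lemma is a version, in terms of permutations, of the bijections with mobiles of \cite{BDG04,Mi09,BFG}. We include its short proof.

\begin{lem}\label{lem:glue}
$\mathrm{(i)}$ The map $\iota\mapsto\sigma$ is a bijection from gluings to admissible permutations. The cycles of $\sigma$ at integer levels correspond to the vertices which are not sinks.

$\mathrm{(ii)}$ The cycles of $\theta=\sigma^{-1}\psi$ correspond to the sinks. The cycle of a sink goes clockwise through the trees rooted there, listing the edges of each tree consecutively, with its root last.
\end{lem}

\begin{proof}
(i) A cycle of $\sigma$ is the list of the outgoing edges at a vertex. At half-integer levels, $\sigma$ records the pairing of the flat sides. Let $e$ be a down side of integer level $h$. To find $\sigma(e)$, we start from $\varphi(\iota e)$ and apply $\rho$ for as long as the current side goes up. Those up sides have levels greater than $h$. Hence $\sigma(e)=\beta_h(\iota e)$, where $\beta_h$ maps the up sides of level $h$ to the down sides of level $h$ and depends only on the gluing at higher levels. The map $\beta_h$ is a bijection because $\sigma$ and $\iota$ are. So, given the gluing at higher levels, the gluings at level $h$ correspond bijectively to the permutations of the down sides of level $h$. We conclude by downward induction on $h$.

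(ii) The children of an edge $f$ are $\iota\rho f,\iota\rho^2f,\dots$, up to the first power for which $\rho^jf$ goes down. We order them in this way, and we order the roots at a sink cyclically in the same way. Let $e\in\mathsf D$, and note that $\varphi e=\rho(\iota e)$.

If $\varphi e$ goes down, then $e$ is the last child of its parent, and that parent is $\sigma^{-1}\varphi e=\theta e$. Otherwise, let $j\ge1$ be such that $\varphi e,\dots,\varphi^je$ go up and $\varphi^{j+1}e=\psi e$, and put $e_i=\iota\varphi^ie$. Then $e_1$ is the next sibling of $e$, or the next root at the same sink. Since $\rho e_i=\varphi^{i+1}e$, the edge $e_{i+1}$ is the first child of $e_i$ for $i<j$, the edge $e_j$ has no child, and $\sigma e_j=\psi e$. Thus $\theta e=e_j$. In both cases, $\theta e$ is the successor of $e$ in the post-order traversal of the forest.
\end{proof}

Let $X_e$ be the matrix carried by $e\in\mathsf D$, where the down half of a flat side carries $S_h$. Wick's formula for the Gaussian entries of the $Z_h$ and $S_h$ gives
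\begin{equation}\label{eq:wick}
\E\Big[\prod_{e\in\mathsf D}(X_e)_{a_eb_e}\Big]=\sum_{\sigma\text{ admissible}}\ \prod_{e\in\mathsf D}\ind_{\{a_e=b_{\sigma^{-1}e}\}}\prod_{C\text{ cycle of }\sigma}\omega(C).
\end{equation}
Here $\omega(C)=u\prod_{e\in C}(\Lambda^{-1})_{a_ea_e}$ at integer levels. At half-integer levels, $\omega(C)=u^{-1}$ in the general case and $\omega(C)=0$ in the bipartite case. In a product of traces we have $b_e=a_{\psi e}$. The indices $a_e$ are then constant along the cycles of $\psi\sigma^{-1}=\sigma\theta\sigma^{-1}$, which we call \emph{loops}.

In the general case we write $\hbar=1/u$ and $\langle F\rangle=\E[\Theta F]/\E[\Theta]$.

\begin{prop}\label{prop:wick}
In the general case, let $F$ be the product of the traces of $k\ge1$ given polygons, regarded as boundaries. Then $\langle F\rangle$ is a sum over the ways to glue these to inner faces with heights in $\{0,\dots,L\}$, so that every component contains a boundary. The weight is multiplicative over components. A component $\m$ of genus $g$ with $s$ boundaries and $j$ sinks has weight
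\[
w(\m)\,\hbar^{2g+s+j-2}N^j .
\]
In particular, $\langle F\rangle$ is a polynomial in $N$. Its linear term counts the connected gluings with a single sink $v$, and in these the height equals $d(v,\cdot)$ plus a constant.
\end{prop}

\begin{proof}
By \eqref{eq:wick} and Lemma~\ref{lem:glue}, a gluing receives a factor $\hbar$ for each edge of the original map, $u$ for each vertex which is not a sink, and $N$ for each sink. The expansion of $\Theta$ adds a factor $uq_p$ for each inner face of degree $p$. Its factorials and its factors $1/p$ remove the numbering and the distinguished corners of these faces. Division by $\E[\Theta]$ removes the components without boundaries. Euler's formula gives the power of $\hbar$. Every component has a sink. If there is only one sink, then every vertex is joined to it by a descending path, which must be a geodesic.
\end{proof}

\subsection{Concentration}

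\begin{lem}\label{lem:conc}
In the general case, fix $N$ and $L$. Let $X_1,\dots,X_r$ be polynomials in the entries of the matrices, with coefficients in $\A$. Then $\langle X_1\cdots X_r\rangle$ is a polynomial in $\hbar$. If at least $\nu$ of the $X_i$ satisfy $\langle X_i\rangle=O(\hbar)$, then $\langle X_1\cdots X_r\rangle=O(\hbar^{\lceil\nu/2\rceil})$.
\end{lem}

\begin{proof}
Each $R_h$ is the average of $u$ independent copies of a matrix whose law does not depend on $u$. So a joint cumulant of $j$ of its entries is a constant times $\hbar^{j-1}$. The same is true of $S_h$.

By the formula of Leonov and Shiryaev \cite{LS}, the joint cumulant of $j$ monomials is a sum over the partitions of their factors which connect all $j$ monomials, each partition contributing the product of the cumulants of its parts. Such a partition satisfies $\sum(|\text{part}|-1)\ge j-1$. So the cumulant $\kappa$ of $j$ polynomials is a polynomial in $\hbar$ which is $O(\hbar^{j-1})$.

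Write $\Theta=e^{u\mathcal V}$. The cumulant of $X_1,\dots,X_j$ for $\langle\cdot\rangle$ is
\[
\sum_{f\ge0}\frac{u^f}{f!}\,\kappa(X_1,\dots,X_j,\underbrace{\mathcal V,\dots,\mathcal V}_{f}),
\]
which is again $O(\hbar^{j-1})$. Finally, expand the moment in cumulants. A part containing $j$ of the $\nu$ special factors contributes $O(\hbar^{\lceil j/2\rceil})$.
\end{proof}

\subsection{Integration by parts}

We now take the bipartite case. Split $\{1,\dots,N\}$ into $k$ \emph{colours} of sizes $N_1,\dots,N_k\ge1$. Let $P_j$ be the diagonal projection onto colour $j$, and let $\Lambda=\sum_j\lambda_jP_j$, with distinct $\lambda_j>0$. For $A\subseteq\{1,\dots,k\}$, set
\[
\Omega_A=\sum_{\pi\text{ permutation of }A}u^{c(\pi)}\prod_{(j_1\dots j_r)\text{ cycle of }\pi}\tr(P_{j_1}R_1P_{j_2}R_1\cdots P_{j_r}R_1).
\]
We abbreviate $A\cup\{1\}$ to $A+1$, and $(A\cup\{1\})\setminus\{i\}$ to $A+1-i$.

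\begin{prop}\label{prop:ward}
For $L\ge2$ and $A\subseteq\{2,\dots,k\}$,
\[
\E[\Theta\Omega_{A+1}]=u\,\E\big[\Theta\tr(P_1R_L)\Omega_A\big]+\sum_{i\in A}\frac{N_1\E[\Theta\Omega_A]-N_i\E[\Theta\Omega_{A+1-i}]}{\lambda_1-\lambda_i}.
\]
\end{prop}

The proof combines two classical ideas. One is the Lax pair of the Volterra lattice \cite{KvM}, whose relevance to planar mobiles is known \cite{BDG03,BEGO}; the matrix equations of \cite{BS} suggested looking for a non-commutative version. The other is the Ward identity for rotations in an external field, as in \cite{DGMR}.

\begin{proof}
Write $P=P_1$ and $\lambda=\lambda_1$, so that $\Lambda P=P\Lambda=\lambda P$. In this proof $R_h$ is read as $0$ unless $1\le h\le L$. Let $T_h=\sum_{h'\le h}R_{h'}$ and $T=T_L$. Define a derivation $\X$ on polynomials in the entries of the $R_h$ by
\[
\X R_h=R_h\Gamma_{h-1}-\Gamma_hR_h,\qquad\text{where }\Gamma_h=PT_{h+1}-T_{h-1}P .
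\]

\emph{Step 1: $\X$ annihilates $\Theta$.} Let $U$ be the part of $Q$ above the diagonal, and let $J=PU^2+\mathrm{diag}(\Gamma_0,\dots,\Gamma_L)$, where $P$ acts in each block. Since $U$ commutes with $PU^2$, the only blocks of $[Q,J]$ which could be non-zero are
\[
[Q,J]_{h,h+1}=R_hP-PR_{h+2}+\Gamma_{h+1}-\Gamma_h=0,\qquad [Q,J]_{h,h-1}=R_h\Gamma_{h-1}-\Gamma_hR_h .
\]
Thus $\X Q=[Q,J]$, so that $\X\Tr(Q^p)=0$ for all $p$, and $\X\Theta=0$.

\emph{Step 2: $\X$ inserts the colour $1$.} We have $\X R_1=R_1PR_1-PT_2R_1$. In $\Omega_A$, each $R_1$ is preceded by some $P_j$ with $j\ne1$, and $P_jP=0$. So $\X$ inserts $1$ after each element of each cycle in turn. The remaining permutations of $A+1$ are those which fix $1$. Therefore
\begin{equation}\label{eq:insert}
\Omega_{A+1}=\X\Omega_A+u\tr(PR_1)\,\Omega_A .
\end{equation}

\emph{Step 3: the adjoint of $\X$.} Let $\partial_{h,Y}$ be the derivation which sends $R_h$ to $Y$ and the other matrices to $0$. For a constant matrix $M$ and a polynomial $F$, Gaussian integration by parts along $Z_h\mapsto MZ_h$ and along $Z_h^*\mapsto Z_h^*M$ gives
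\begin{equation}\label{eq:ibp}
\begin{split}
\E[\partial_{h,MR_h}F]&=\E\big[(\tr(\Lambda MR_h)-u\tr M)F\big],\\
\E[\partial_{h,R_hM}F]&=\E\big[(\tr(\Lambda R_hM)-u\tr M)F\big].
\end{split}
\end{equation}
Let $E_{ab}$ be the elementary matrices. Then
\[
\X=\sum_{h=1}^L\sum_{a,b}\Big((\Gamma_{h-1})_{ab}\,\partial_{h,R_hE_{ab}}-(\Gamma_h)_{ab}\,\partial_{h,E_{ab}R_h}\Big).
\]
Both $\Gamma_{h-1}$ and $\Gamma_h$ depend on $R_h$ only through the term $PR_h$, so
\[
\sum_{a,b}\partial_{h,R_hE_{ab}}(\Gamma_{h-1})_{ab}=N\tr(PR_h),\qquad
\sum_{a,b}\partial_{h,E_{ab}R_h}(\Gamma_h)_{ab}=N_1\tr R_h .
\]
Next, $\sum_h\tr(\Gamma_{h-1}-\Gamma_h)=\tr(\Gamma_0-\Gamma_L)=\tr(P(R_1-R_L))$. Finally,
\begin{align*}
\sum_h\tr\big(\Lambda\,\X R_h\big)&=\sum_h\tr\big(PT_h\Lambda R_h+PR_h\Lambda T_{h-1}\big)-\lambda\sum_h\tr\big(PR_hT_{h-2}+PT_{h+1}R_h\big)\\
&=\tr\big(PT(\Lambda-\lambda)T\big),
\end{align*}
because each of the two sums contains every ordered pair $(R_h,R_{h'})$ exactly once. Applying \eqref{eq:ibp} to $(\Gamma_{h-1})_{ab}F$ and $(\Gamma_h)_{ab}F$, we obtain
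\begin{equation}\label{eq:adj}
\E[\X F]=\E\Big[\Big(\tr\big(PT(\Lambda-\lambda)T\big)-N\tr(PT)+N_1\tr T-u\tr\big(P(R_1-R_L)\big)\Big)F\Big].
\end{equation}

\emph{Step 4: rotations.} Let $\D_{ab}$ be the derivation which sends every $R_h$ to $[R_h,E_{ab}]$. It annihilates $\Theta$. By \eqref{eq:ibp},
\[
\E[\D_{ab}F]=(\Lambda_{bb}-\Lambda_{aa})\,\E[T_{ba}F].
\]
Let $a$ have colour $1$ and $b$ have colour $i\ne1$. We use the last identity twice, along with $\D_{ab}T_{ab}=T_{aa}-T_{bb}$, to get
\[
(\lambda_i-\lambda)\E[T_{ab}T_{ba}F]=\E[\D_{ab}(T_{ab}F)]=\E[(T_{aa}-T_{bb})F]+\frac{\E[\D_{ba}\D_{ab}F]}{\lambda-\lambda_i}.
\]
Sum this over all such $a$ and $b$. The left-hand sides add up to $\E[\tr(PT(\Lambda-\lambda)T)F]$, and the terms $T_{aa}-T_{bb}$ add up to $N\tr(PT)-N_1\tr T$. So \eqref{eq:adj} becomes
\begin{equation}\label{eq:adj2}
\E[\X F]+u\,\E\big[\tr(P(R_1-R_L))F\big]=\sum_{i\ne1}\ \sum_{\substack{a\text{ of colour }1\\ b\text{ of colour }i}}\frac{\E[\D_{ba}\D_{ab}F]}{\lambda_1-\lambda_i}.
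\end{equation}

Now take $F=\Theta\Omega_A$. Since traces are invariant under conjugation, $\D_{ab}$ acts on $\Omega_A$ by replacing each constant matrix $M$ in turn by $[E_{ab},M]$. For $j\in A$, the commutator $[E_{ab},P_j]$ is $E_{ab}$ if $j=i$ and $0$ otherwise. Similarly, $[E_{ba},P_j]=0$ for $j\in A\setminus\{i\}$. Hence $\D_{ba}\D_{ab}\Omega_A$ vanishes if $i\notin A$. If $i\in A$, it is $\Omega_A$ with $P_i$ replaced by $[E_{ba},E_{ab}]=E_{bb}-E_{aa}$. Summing over $a$ and $b$ gives $N_1\Omega_A-N_i\Omega_{A+1-i}$. The result follows from \eqref{eq:adj2}, Step 1 and \eqref{eq:insert}.
\end{proof}

\section{Distances, cells and scaling limits}\label{sec:proofs}

It is enough to prove each identity up to degree $D$, for every $D$. Once $D$ and the other parameters are fixed, only finitely many maps are involved. We take $L$ so large that the upper bound on heights excludes none of them.

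\subsection{Identification of distances}\label{sec:dist}

We work in the general case. For a polynomial $F$ in traces, let $\tau(F)$ be the coefficient of $N\hbar^{2g+k-1}$ in $\langle F\rangle$. The idea is to express the distances through the matrices
\[
F_n=(Q^n)_{00}R_0,\qquad n\ge0,
\]
whose moments can be computed without reference to distances.

\begin{lem}\label{lem:left}
We have $\displaystyle\widehat G_g(\bl)=\tau\Big(\prod_{i=1}^k\ \sum_{0\le h<\ell_i}\tr(Q^{p_i})_{hh}\Big)$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:wick}, the right-hand side counts pairs $(\m,v)$ of genus $g$ together with a height $h_*\ge0$ for $v$, such that $h_*+d(v,o_i)<\ell_i$ for all $i$. The number of choices of $h_*$ is $(\min_i(\ell_i-d(v,o_i)))_+$.
\end{proof}

\begin{lem}\label{lem:right}
Fix $r_1,\dots,r_k\ge1$ and non-negative integers $(n_j,j\in I)$. Then
\[
\tau\Big(\prod_{i=1}^k\tr\big(F_{n_{i,0}}F_{n_{i,1}}\cdots F_{n_{i,r_i-1}}\big)\Big)=\sum_\Delta\Delta\Big[\prod_{j\in I}x_j^{n_j}\Big],
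\]
where the sum is over all diagrams of order $2g+k-1$, reduced or not, with the given $r_1,\dots,r_k$.
\end{lem}

\begin{proof}
Expand the left-hand side in traces of polygons. For each $j\in I$, the boundaries contain a walk of $n_j$ sides from height $0$ to height $0$, with non-negative heights. This walk is followed by a side $d_j$ going down to $-1$, and preceded by a side $u_j$ coming up from $-1$. Thus $d_j$ is followed by $u_{\gamma j}$. No other corner has height $-1$.

By Proposition~\ref{prop:wick}, we must count the connected gluings of genus $g$ with a single sink $v$. This sink is the only vertex of height $-1$, and the heights are $d(v,\cdot)-1$. We may therefore forget the heights. What we count is all connected gluings of genus $g$ in which the sides $d_j$ are glued to the sides $u_j$, and the corners between $d_j$ and $u_{\gamma j}$ form a single vertex $v$. Indeed, in any such gluing, $d(v,\cdot)-1$ is a height function of the required form.

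Say that $d_j$ is glued to $u_{\eta j}$. Then the condition on $v$ is that $\eta^{-1}\gamma$ has a single cycle. Delete $v$ and its $|I|$ edges. The end of the walk $j$ is now joined to the start of the walk $\eta j$. So each cycle $C$ of $\eta$ becomes a boundary of degree $\sum_{j\in C}n_j$, which we root at the start of the walk with the least index. If this degree is zero, we get an isolated vertex. The remaining sides are glued arbitrarily, subject only to each component containing one of these boundaries. The components and their genera define the blocks $B$ and the integers $g_B$. Summing their weights gives $\Delta[\prod_jx_j^{n_j}]$.

The deletion removes one vertex and $|I|$ edges, and replaces $k$ faces by $c(\eta)$ faces. By Euler's formula,
\[
2-2g=1-|I|+k-c(\eta)+\sum_B(2-2g_B).
\]
Since $\sum_B|B|=c(\eta)$, this says that $\Delta$ has order $2g+k-1$.
\end{proof}

\begin{lem}\label{lem:hankel}
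For $1\le\ell\le L$ and $p\ge1$, let $H=(F_{a+b})_{0\le a,b<\ell}$ and $H^{(p)}=(F_{a+b+p})_{0\le a,b<\ell}$. There is a block matrix $C$, whose entries are polynomials in those of $Q$, such that
\[
H^{(p)}=CH\qquad\text{and}\qquad\Tr C=\sum_{0\le h<\ell}\tr(Q^p)_{hh}.
\]
\end{lem}

\begin{proof}
For $0\le a,b,h,h'<\ell$, let $M_{ah}=(Q^a)_{0h}$, $M'_{hb}=(Q^b)_{h0}R_0$ and $\widetilde Q_{hh'}=(Q^p)_{hh'}$. Since $Q$ is tridiagonal, $(Q^a)_{0h}$ and $(Q^a)_{h0}$ vanish for $h>a$. Hence $H=MM'$ and $H^{(p)}=M\widetilde QM'$. The matrix $M$ is block triangular with identity blocks on the diagonal, so its inverse has polynomial entries. Take $C=M\widetilde QM^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dist}]
Let $\nu=4g+2k-1$. Consider first a single pair $(\ell,p)$. Regard $\bar H=\bar H_\ell$ as a block matrix with scalar blocks, and put $Y=\mathrm{Id}-H\bar H^{-1}$. By Lemma~\ref{lem:hankel}, $C(\mathrm{Id}-Y)=H^{(p)}\bar H^{-1}$, so
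\begin{equation}\label{eq:split}
\Tr C=\Tr\Big(H^{(p)}\bar H^{-1}\sum_{j=0}^{\nu-1}Y^j\Big)+\Tr(CY^\nu).
\end{equation}

We claim that the last term can be ignored. For fixed $N$, Proposition~\ref{prop:wick} shows that the terms of order $\hbar^0$ in $\langle\tr F_n\rangle$ come from planar maps with one sink. By Lemma~\ref{lem:right} for $g=0$ and $k=r_1=1$, they add up to $NW_0(n)$. Moreover, $\langle F_n\rangle$ is a scalar matrix, by invariance under unitary conjugation. Thus $\langle F_n\rangle=W_0(n)\mathrm{Id}+O(\hbar)$, and every entry of $Y$ has mean $O(\hbar)$.

Now multiply together the identities \eqref{eq:split} for $(\ell_i,p_i)$, $1\le i\le k$. By Lemma~\ref{lem:conc}, the terms which contain a factor $\Tr(CY^\nu)$ have mean $O(\hbar^{2g+k})$, for every fixed $N$. The sum of these terms is the difference of two polynomials in traces of polygons, so its mean is a polynomial in $N$. Its coefficient of $\hbar^{2g+k-1}$ vanishes for every $N$, and so $\tau$ annihilates it. This proves the claim.

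Define integers $c_1,\dots,c_\nu$ by
\begin{equation}\label{eq:cr}
\sum_{j=0}^{\nu-1}(1-x)^j=\sum_{r=1}^\nu c_rx^{r-1}.
\end{equation}
The first term on the right of \eqref{eq:split} is $\sum_rc_r\Tr\big(H^{(p)}\bar H^{-1}(H\bar H^{-1})^{r-1}\big)$. The $r$th trace here is obtained from the polynomial $x_0^p\prod_{a\in\mathbb Z/r\mathbb Z}K_\ell(x_a,x_{a+1})$ by replacing each monomial $\prod_ax_a^{n_a}$ by $\tr(F_{n_0}\cdots F_{n_{r-1}})$. So Lemmas~\ref{lem:left}, \ref{lem:right} and \ref{lem:hankel} give
\begin{equation}\label{eq:unreduced}
\widehat G_g(\bl)=\sum_{1\le r_1,\dots,r_k\le\nu}c_{r_1}\cdots c_{r_k}\sum_\Delta\Delta\bigg[\prod_{i=1}^k\Big(x_{i,0}^{p_i}\prod_aK_{\ell_i}(x_{i,a},x_{i,a+1})\Big)\bigg],
\end{equation}
where the inner sum is over all diagrams of order $2g+k-1$ with the given $r_i$.

It remains to reduce the diagrams. Inserting or deleting an idle position $(i,a)$, $a\neq0$, changes neither the order nor the number of cycles of $\eta^{-1}\gamma$. By \eqref{eq:repro}, it does not change the value of the diagram in \eqref{eq:unreduced} either. A reduced diagram with lengths $s_1,\dots,s_k$ arises in this way from $\prod_i\binom{r_i-1}{s_i-1}$ diagrams with lengths $r_1,\dots,r_k$. By \eqref{eq:nonidle}, $s_i\le\nu$. Setting $x=1+y$ in \eqref{eq:cr} and comparing coefficients of $y^{s-1}$, we find $\sum_rc_r\binom{r-1}{s-1}=(-1)^{s-1}$ for $1\le s\le\nu$. So the total coefficient of the reduced diagram is $\prod_i(-1)^{s_i-1}$, as required.
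\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:small}]
In (i) the order is 1, and $\eta$ is a transposition joining the two cycles of $\gamma$. In (ii) the order is 2, and the non-idle positions form one of four patterns:
\begin{itemize}
\item a fixed point in a block with $g_B=1$;
\item two fixed points in the same block;
\item a 3-cycle, for which just one of the two orientations is allowed;
\item two transpositions, which must cross.
\end{itemize}
In each case, the position $(i,0)$ either belongs to the pattern or is idle. These two possibilities have opposite signs and give the two terms of $\dot K$.
\end{proof}

\subsection{Identification of cells}

We return to the bipartite case, with $L>D+1$, and write $t_j=1/\lambda_j$. In the expansion \eqref{eq:wick}, a loop of length $r$ contributes $\sum_jN_jt_j^r$ if it meets no projection. It contributes $N_jt_j^r$ if it meets only $P_j$, and $0$ if it meets two different projections. So $\E[\Theta\Omega_A]$ is a polynomial in $N_1,\dots,N_k$. Let $\mathcal Z_A$ be the coefficient of the monomial $\prod_{j\in A}N_j$ in it. This coefficient collects the terms in which every loop meets exactly one projection.

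For non-empty $A$, let
\[
\mathcal C_A=u^2(|A|-1)!\prod_{j\in A}t_j+\sum_\m u^{\#\text{vertices}+\#\text{faces}}\,w(\m)\prod_{j\in A}t_j^{m_j+1},
\]
where the sum is over the marked maps with at least one edge whose marks are indexed by $A$.

\begin{lem}\label{lem:cells}
We have $\mathcal Z_A=\sum\prod_B\mathcal C_B$, where the sum is over the partitions of $A$ and the product is over their parts.
\end{lem}

\begin{proof}
Fix the polygons coming from $\Theta$, and a permutation $\pi$ in $\Omega_A$. Label by $j\in A$ the copy of $R_1$ which follows $P_j$, and call it a mark. Formula \eqref{eq:wick} gives a sum over the level-preserving permutations $\hat\sigma$ of $\mathsf D\cup A$, where marks have level 1. Extend $\psi$ by the identity on $A$, and $\pi$ by the identity on $\mathsf D$. The loops are then the cycles of $\pi\chi$, where $\chi=\psi\hat\sigma^{-1}$.

Each loop contains exactly one mark if and only if two conditions hold: every cycle of $\chi$ contains a mark, and $\pi^{-1}$ is the first-return map of $\chi$ on $A$. So $\pi$ is determined by $\hat\sigma$, and it has as many cycles as $\chi$. The loop of $j$ then consists of $j$ and of the elements which follow it under $\chi$, up to but excluding the next mark.

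Deleting the marks from $\hat\sigma$ gives an admissible permutation $\sigma$, and hence a gluing. To recover $\hat\sigma^{-1}$ from $\sigma^{-1}$, we insert a possibly empty list of marks after each edge of level 1, and we add some cycles made of marks only. A cycle of the latter kind is also a cycle of $\chi$, and has weight $u^2\prod t_j$. These cycles account for the first term of $\mathcal C_B$.

The other cycles of $\chi$ are those of $\sigma\theta\sigma^{-1}$, with the same lists inserted after the edges of level 1. Since $\sigma$ preserves levels, we may rename the edges by $\sigma^{-1}$ and regard the lists as inserted in $\theta$. Put the list which follows an edge $e$ in the corner which follows $e$ clockwise about its lower end. In this way the lists correspond bijectively to the placements of marks in corners of height 0.

By Lemma~\ref{lem:glue}(ii), the condition on $\chi$ says that every sink carries a mark. Equivalently, the height is the distance to the set of marked vertices. Colouring the even heights black, we thus obtain every collection of marked maps, with its unique compatible height function. By the same lemma, the edges which follow the mark $j$ up to the next mark form exactly the cell of $j$. So the loop of $j$ has weight $t_j^{m_j+1}$. Finally, there is one factor $u$ for each vertex which is not a sink (from $\hat\sigma$), for each sink (from $\pi$), and for each face (from $\Theta$).
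\end{proof}

\begin{lem}\label{lem:rec}
For non-empty $A\subseteq\{2,\dots,k\}$,
\[
\mathcal C_{A+1}=\sum_{i\in A}\frac{\mathcal C_A-\mathcal C_{A+1-i}}{\lambda_1-\lambda_i}.
\]
\end{lem}

\begin{proof}
We extract the coefficient of $\prod_{j\in A+1}N_j$ in Proposition~\ref{prop:ward}, allowing $A$ to be empty for the moment. Consider a term in the Wick expansion of $\E[\Theta\tr(P_1R_L)\Omega_A]$. Group its traces into clusters, by linking two traces when they meet a common cycle of the Wick permutation. Each loop stays in one cluster. Two linked traces have a level in common, and the levels in a polygon with $p$ sides differ by less than $p$. The polygons have at most $D<L-1$ sides in all, so the cluster of $\tr(P_1R_L)$ does not reach level 1. In particular, it contains no trace of $\Omega_A$.

The sum therefore factorizes, and the first term on the right in Proposition~\ref{prop:ward} contributes $\Xi\,\mathcal Z_A$, with $\Xi$ independent of $A$. We obtain
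\[
\mathcal Z_{A+1}=\Xi\,\mathcal Z_A+\sum_{i\in A}\frac{\mathcal Z_A-\mathcal Z_{A+1-i}}{\lambda_1-\lambda_i}.
\]
Now use Lemma~\ref{lem:cells}. Separate the part containing $1$ in $\mathcal Z_{A+1}$ and in $\mathcal Z_{A+1-i}$, and the part containing $i$ in the term $\mathcal Z_A$ of the $i$th summand. The identity becomes $\sum_{B\subseteq A}\varepsilon_B\,\mathcal Z_{A\setminus B}=0$, where $\varepsilon_\emptyset=\mathcal C_{\{1\}}-\Xi$ and
\[
\varepsilon_B=\mathcal C_{B+1}-\sum_{i\in B}\frac{\mathcal C_B-\mathcal C_{B+1-i}}{\lambda_1-\lambda_i}\qquad\text{for }B\ne\emptyset .
\]
Since $\mathcal Z_\emptyset=1$, induction on $|A|$ shows that every $\varepsilon_A$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vor}]
A monomial in $q$ and a power of $u$ specify the face degrees and the genus. Let $c_A$ be the corresponding coefficient of $\mathcal C_A$, and let $\mathcal N$ be the number of rooted maps of this type. Write $\mathsf h_n$ for the sum of all monomials of degree $n$ in its arguments. We claim that
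\begin{equation}\label{eq:cA}
c_A=(|A|-1)!\ \mathcal N\ \mathsf h_n(t_j,j\in A)\prod_{j\in A}t_j .
\end{equation}
If $|A|=1$, this is clear, since a map with one mark is a rooted map. For any list $\mathbf t$ of further variables,
\[
\frac{t_i\,\mathsf h_n(t_i,\mathbf t)-t_1\,\mathsf h_n(t_1,\mathbf t)}{\lambda_1-\lambda_i}=t_1t_i\,\mathsf h_n(t_1,t_i,\mathbf t).
\]
So if \eqref{eq:cA} holds for sets of size $|A|$, then the $|A|$ terms in Lemma~\ref{lem:rec} are equal, and their sum is the right-hand side of \eqref{eq:cA} for $A+1$. By symmetry in the colours, this proves the claim.

Thus every vector $(m_1,\dots,m_k)$ with sum $n$ is attained by exactly $(k-1)!\,\mathcal N$ marked maps. A marked map has no non-trivial automorphism, so it has exactly $n$ rootings. The procedure in the theorem therefore produces a uniform marked map.
\end{proof}

\subsection{Passing to the limit}

We use three known facts about maps with large faces. Fix $\alpha\in(1,2)$ and a critical non-generic weight sequence of exponent $\alpha$, in the sense of \cite{CMR}. Let $M_v$ be the corresponding Boltzmann rooted planar bipartite map, conditioned to have $v$ vertices. Given its face degrees, $M_v$ is uniform.
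\begin{enumerate}
\item[(F1)] Equip the vertex set of $M_v$ with the uniform measure and with the distance $cv^{-1/(2\alpha)}d$, for a suitable constant $c>0$. As $v\to\infty$, it converges in distribution to $\mathcal S_\alpha$ for the Gromov--Hausdorff--Prokhorov topology \cite[Theorem 1.1]{CMR}.
\item[(F2)] The number of edges of $M_v$, divided by $v$, converges in probability to a positive constant \cite{Kortchemski,Marzouk}.
\item[(F3)] The image of $\mathrm{Vol}$ under the distance from a $\mathrm{Vol}$-distributed point has the same law as the image of Lebesgue measure on $[0,1]$ under $s\mapsto Z_s-\min Z$. Here $Z$ is the label process on the stable looptree. Given the looptree, $Z_s-Z_t$ is a centred Gaussian variable whose variance is the resistance between the points coded by $s$ and $t$, and this is positive for almost all $(s,t)$ \cite{LGM,CMR}.
\end{enumerate}

Theorem~\ref{thm:vor} concerns edges and (F1) concerns vertices, so we need to compare the two.

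\begin{lem}\label{lem:couple}
Let $M$ be uniform among the rooted planar bipartite maps with given face degrees, having $n$ edges and $v$ vertices, and let $1\le b\le n$. Given $M$, one can couple a uniform vertex $X$ with the black end $Y$ of a uniform edge in such a way that, for all $x>0$,
\[
\Prob\big(d(X,Y)>x+1\big)\le\frac{4b}x+\sqrt{\frac{n+1}{b(v-1)}}+\frac2v .
\]
\end{lem}

\begin{proof}
Choose a uniform vertex $*$ and encode $(M,*)$ by its mobile \cite{BDG04}. Let $y_0,\dots,y_n=y_0$ be the labelled vertices met along the contour of the mobile. These are the vertices of $M$ other than $*$, with repetitions. We use the following standard properties of the encoding (see \cite{BDG04,LGM,Marzouk}).
\begin{itemize}
\item The indices $0,\dots,n-1$ are in bijection with the edges of $M$, and the edge $i$ is incident to $y_i$.
\item The labels $h_i=d(*,y_i)$ satisfy $h_{i+1}\ge h_i-1$ and $d(y_i,y_{i+1})\le|h_{i+1}-h_i|+2$. Since $h_n=h_0$, it follows that $\sum_id(y_i,y_{i+1})\le4n$.
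\item Let $\zeta_i=1$ if $i$ is the last visit to $y_i$, and $\zeta_i=0$ otherwise. By the bijection of Janson and Stef\'ansson \cite{JS}, $(\zeta_i,0\le i\le n)$ indicates the leaves, in depth-first order, of a uniform plane tree with given degrees. By the cycle lemma, a uniform cyclic shift turns it into a uniform arrangement of $v-1$ ones in $n+1$ places.
\end{itemize}
Take indices modulo $n+1$. Choose $J$ uniformly among the last visits, and then $J'$ uniformly in $\{J-b+1,\dots,J\}$. The vertex $y_J$ is uniform on the vertices other than $*$. The law of $J'$ has density $\Sigma_i/\bar\Sigma$ with respect to the uniform law, where
\[
\Sigma_i=\zeta_i+\dots+\zeta_{i+b-1},\qquad\bar\Sigma=\frac{b(v-1)}{n+1}.
\]
For a uniform index $i$, the variable $\Sigma_i$ is hypergeometric, with mean $\bar\Sigma$ and variance at most $\bar\Sigma$. So the expected total variation distance between the law of $J'$ and the uniform law is at most $\bar\Sigma^{-1/2}$.

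We can therefore find a uniform vertex $X$ and a uniform $J''\in\{0,\dots,n-1\}$ such that $(X,J'')=(y_J,J')$ except with probability at most $\bar\Sigma^{-1/2}+2/v$. Let $Y$ be the black end of the edge $J''$. When $(X,J'')=(y_J,J')$, we have
\[
d(X,Y)\le1+\sum_{i=J''}^{J''+b-1}d(y_i,y_{i+1}).
\]
The last sum has mean at most $4b$, and Markov's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
By (F1), the rescaled distances between finitely many independent uniform vertices of $M_v$ converge jointly in distribution to those between independent points of $\mathcal S_\alpha$. Apply Lemma~\ref{lem:couple} given the face degrees, with $b=\lfloor v^{1/(4\alpha)}\rfloor$, and use (F2). We see that the same convergence holds for the black ends of independent uniform edges.

Let $n$ be the number of edges of $M_v$. Insert $k$ marks as in Theorem~\ref{thm:vor}. Except with probability $O(k^2/n)$, the sources can be taken to be the black ends of $k$ independent uniform edges. Fix $j_1,\dots,j_r\in\{1,\dots,k\}$, and let $e_1,\dots,e_r$ be further independent uniform edges. Then
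\[
\E\Big[\prod_{a=1}^r\frac{m_{j_a}}n\Big]=\Prob\big(e_a\text{ is in the cell of }j_a\text{ for all }a\big).
\]
If an edge is in the cell of $j$, then the source of $j$ is a nearest source to both of its ends. By (F3), a point sampled from $\mathrm{Vol}$ is almost surely at different distances from $\xi_1,\dots,\xi_k$. The portmanteau theorem now shows that the right-hand side converges to $\E[\prod_aV_{j_a}]$. By Theorem~\ref{thm:vor}, and since $n\to\infty$, the left-hand side converges to the corresponding moment of $\mathrm{Dir}(1,\dots,1)$. These moments determine the law.
\end{proof}

\section{Complements and connections}\label{sec:complements}

\subsection{Trees and Brownian surfaces}\label{sec:trees}

For planar maps with a single face, Theorem~\ref{thm:vor} is an exact discrete form of the result of \cite{ABACFG} for the Brownian tree. For quadrangulations of fixed genus, the proof of Theorem~\ref{thm:stable} applies with \cite[Theorem 1.1]{BM} in place of (F1). The comparison of edges with vertices and the absence of ties are proved in \cite[Section 2]{Ch19}. So the statement conjectured there for Brownian surfaces follows as well.

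It matters that we prescribe the degrees of the faces, and not those of the vertices.

\begin{prop}
Let $V$ be the mass of one of the two Voronoi cells of two uniform points in the $\alpha$-stable tree, $\alpha\in(1,2]$. Then
\[
\E[V(1-V)]=\frac{\alpha-1}{2(2\alpha-1)} .
\]
In particular, $V$ is not uniform when $\alpha<2$.
\end{prop}

\begin{proof}
By invariance under uniform re-rooting \cite{HPW}, we may take the two points to be the root and the first leaf in the construction of \cite{GH}. Then $\E[V(1-V)]$ is the probability that the second leaf branches off the first half of the path between them, and the third leaf branches off the second half. By \cite[Section 3.3]{GH}, the third leaf is attached to the edge leading to the first leaf with probability $(\alpha-1)/(2\alpha-1)$. Given this shape, the relative lengths of the three edges of the path are $\mathrm{Dir}(1,1,1)$, by \cite[Proposition 1.6]{GH}. The midpoint of the path then lies in the middle edge with probability $1/2$.
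\end{proof}

\subsection{Tridiagonal models}

The following observation is not used in the proofs, but it explains the choice of $Q$. The block Lanczos algorithm, with blocks of size $N$, turns a $u\times u$ Gaussian Hermitian matrix into a block tridiagonal one. This has the same form as $Q$, except that $R_h$ has $u-hN$ degrees of freedom instead of $u$. For $N=1$ we get the tridiagonal model of \cite{DE}, in which the weight of a vertex depends linearly on its height. Such weights are familiar from the method of orthogonal polynomials, and their resemblance to the equations for distances is pointed out in \cite{BG12}. For $N=0$ the dependence on the height disappears, and Proposition~\ref{prop:wick} says that the height becomes the graph distance. Taking the linear term in $N$ is the replica method, as used for one-face maps in \cite{BH}. Here it is an exact operation on polynomials.

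\begin{rem}
We have not taken the scaling limit of Theorem~\ref{thm:dist}. We expect that $K_\ell$ can be replaced by its limit at the edge of the spectrum, which would give the distance laws of Brownian surfaces as finite sums of integrals, but this needs estimates which we do not provide.
\end{rem}

\begin{rem}
Theorem~\ref{thm:dist} describes distances from one vertex. The joint law of all the mutual distances between four or more points, which for stable trees is given by line-breaking, does not seem to be accessible from the Wishart chain.
\end{rem}

\end{document}
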